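# The inverse theorem for directional Gowers norms, and box factors of commuting transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the inverse theorem for the Gowers norms on $(\mathbb Z/N\mathbb Z)^d$, $N$ prime, along any fixed family of rational subspaces, in the sharp form conjectured by Milićević. We deduce a structure theorem for all of Host's box seminorms: in a suitable extension of any $\mathbb Z^d$-system, every box factor is an explicit join of Host–Kra factors of subgroups.

## 1. Introduction

### 1.1. Results

Let $\mathbf H=(H_1,\dots,H_k)$ be subspaces of $\mathbb Q^d$, with repetitions allowed. For $\emptyset\ne A\subseteq[k]$ put $H_A=\sum_{i\in A}H_i$. For a prime $N$ we also write $H$ for the image of $H\cap\mathbb Z^d$ in $\mathbb F_N^d$. With $\Delta_hf(x)=f(x+h)\overline{f(x)}$, the *directional Gowers norm*, or *box norm*, is defined by
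$$\|f\|_{\mathbf H}^{2^k}=\mathbb E_{x\in\mathbb F_N^d}\,\mathbb E_{h_1\in H_1,\dots,h_k\in H_k}\,\Delta_{h_1}\cdots\Delta_{h_k}f(x).$$
These norms control the patterns $x+nv_0,\dots,x+nv_k$ of the multidimensional Szemerédi theorem, as the Gowers norms control arithmetic progressions.

A *nilmanifold of degree $s$* is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, with a rational filtration $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\dots\supseteq\mathfrak g_{s+1}=0$. A *polynomial sequence* $g:\mathbb Z^m\to G$ has $\log g=\sum_iX_i$, where $X_i$ is a homogeneous polynomial of degree $i$ with values in $\mathfrak g_i$. The *nilsequence* $F(g(x)\Gamma)$ has *complexity at most $M$* if $G/\Gamma$ is among the first $M$ nilmanifolds in a fixed enumeration (with fixed metrics), and $F$ is $1$-bounded and $M$-Lipschitz.

For each subspace $H$, fix a basis of $\mathbb Z^d$ extending a basis of $H\cap\mathbb Z^d$. This identifies every coset of $H$ in $\mathbb F_N^d$ with $\{0,\dots,N-1\}^{\dim H}$. An *$\mathbf H$-structured function of complexity at most $M$* is a product
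$$\prod_{\emptyset\ne A\subseteq[k]}\phi_A,$$
where $\phi_A$ restricts on every coset of $H_A$ to a nilsequence of degree $|A|-1$ and complexity at most $M$. The dependence on the coset is arbitrary.

**Theorem 1.1.** Fix $\mathbf H$. In both statements, $N$ is a sufficiently large prime and $f:\mathbb F_N^d\to\mathbb C$ is $1$-bounded.

1. For every $\alpha>0$ there is $M$ such that, if $\|f\|_{\mathbf H}\ge\alpha$, then $|\mathbb E f\phi|\ge1/M$ for some $\mathbf H$-structured $\phi$ of complexity at most $M$.
2. Conversely, for every $M$ there is $\alpha>0$ such that such a correlation implies $\|f\|_{\mathbf H}\ge\alpha$.

For example, the directions $(1,0),(0,1),(1,1)$ give the norm that controls axis-parallel squares. It is large exactly when $f$ correlates with $a(x)b(y)c(x-y)$ times a nilsequence of degree $2$.

Now let $(X,\mu,T)$ be a measure-preserving $\mathbb Z^d$-action on a standard probability space, and let $\boldsymbol\Lambda=(\Lambda_1,\dots,\Lambda_k)$ be subgroups of $\mathbb Z^d$. Host's box seminorm [13, 20] is defined by letting $\|f\|_{\boldsymbol\Lambda}^{2^k}$ be the mean of $\int\Delta_{h_1}\cdots\Delta_{h_k}f\,d\mu$ along any Følner sequence in $\prod\Lambda_i$. The *box factor* $Z(\boldsymbol\Lambda)$ is characterized by
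$$\mathbb E(f\mid Z(\boldsymbol\Lambda))=0\iff\|f\|_{\boldsymbol\Lambda}=0.$$
Taking $s+1$ copies of one subgroup $\Lambda$ gives the Host–Kra factor $Z_{\Lambda,s}$. On almost every $\Lambda$-ergodic component, this is an inverse limit of $s$-step nilsystems [14, 7].

**Theorem 1.2.** Every $\mathbb Z^d$-system has an extension, again a $\mathbb Z^d$-system, in which for all $k$ and all subgroups $\Lambda_1,\dots,\Lambda_k$,
$$Z(\Lambda_1,\dots,\Lambda_k)=\bigvee_{\emptyset\ne A\subseteq[k]}Z_{\Lambda_A,\,|A|-1},\qquad\text{where }\Lambda_A=\sum_{i\in A}\Lambda_i.$$

Host [13] showed that the averages $\frac1N\sum_{n\le N}\prod_{i=1}^kf_i\circ T^{nv_i}$ are controlled by the seminorm of $f_i$ along the groups $\mathbb Z(v_i-v_j)$, $j\neq i$, where $v_0=0$. Theorem 1.2 therefore gives explicit characteristic factors for all these averages, in an extension that retains every linear relation among the $v_i$.

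For instance, suppose that $d=2$ and no three of $v_0,\dots,v_k$ are collinear. Then the factor for $f_i$ is the join of the $T^{v_i-v_j}$-invariant factors with $Z_{\mathbb Z^2,k-1}$.

### 1.2. Earlier work

*Equal directions.* The case $H_1=\dots=H_k$ is the theory of Host–Kra [14], Ziegler [22] and Green–Tao–Ziegler [12]. Candela and Szegedy [7] unified the ergodic and combinatorial theories through cubic couplings and extended the structure theorem to nilpotent groups. The inverse theorem has recently been extended to all finite abelian groups [6]. Cubic couplings are symmetric in the cube directions, and [7, Remark 5.13] notes that Host's seminorms lie outside that framework.

*Unequal directions.* To our knowledge, the main known cases were the following.

- For linearly independent directions the finitary problem is elementary. The ergodic statement is due to Austin [1] and Host [13].
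- Austin [2, Part II, Theorem 1.1] obtained the characteristic factors above for $d=2$, $k=3$, in general position.
- Austin [3] posed the finitary inverse problem and analysed the extremal case $\|f\|_{\mathbf H}=1$. He noted that no good inverse description was known even for squares.
- Milićević [18] treated the tuples $(G_1,\dots,G_l,G,\dots,G)$ with $G=\bigoplus G_i$ over finite fields. Leng [16] treated their integer and ergodic counterparts. See also [9] for the tuple $(T,S,S)$.

Milićević [18, Conjecture 5 and the discussion following it] conjectured the general answer, both over $\mathbb F_p^n$ and, with nilsequences, over cyclic groups. Theorem 1.1 proves the latter conjecture for every fixed rational configuration. We obtain no effective bounds, and we do not treat $\mathbb F_p^n$ with $p$ fixed.

### 1.3. Method and external inputs

Pull $f$ back to $\prod H_i$, and let $K$ be the kernel of the sum map. The pullback is $K$-invariant and correlates with a product of functions that each omit a variable. The problem is to make these functions $K$-invariant as well, at the cost of nilsequences.

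Section 4 does this when $K$ acts freely on each variable. There the obstruction is a cohomology class, which Section 3 realizes by nilsequences. Section 6 reduces the general case to the free one by replacing the variables, one at a time, with copies of $K$. Section 5 supplies the sharp degrees and is also needed in that reduction.

We use standard simplicial homotopy theory [10], standard descriptive set theory [15], and the following four results.

**(I1) The Gowers inverse theorem and its converse** [12]. Theorem 1.1 holds when every $H_i$ is the whole space. The reference treats $d=1$. The inverse theorem for general $d$ follows through the Freiman embedding $x\mapsto\sum x_i(2N)^{i-1}$, and the converse has the same proof.

**(I2) Equidistribution** [11, Theorem 8.6, with equal side lengths]. Suppose that the average of a function of Lipschitz norm at most $1$ over $(g(x)\Gamma)_{x\in[N]^m}$ differs from its integral by at least $\varepsilon$. Then there is a nonzero homomorphism $\eta:G\to\mathbb R$ with $\eta(\Gamma)\subseteq\mathbb Z$ such that $\eta\circ g=\sum_j\alpha_j\binom xj$ satisfies $\|\alpha_j\|_{\mathbb R/\mathbb Z}\le CN^{-|j|}$ for $j\ne0$. The constant $C$, and a finite set containing $\eta$, depend only on $G/\Gamma$, $m$ and $\varepsilon$.

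**(I3) Wigner's theorem** [21, Theorem 4]; see also [4]. The group cohomology $H^q(\mathbb R^l,\mathbb Z)$, computed with Borel cochains, vanishes for $q>0$.

**(I4) Products of linear ideals** [8, Lemma 3.2]. If $I_1,\dots,I_a$ are ideals generated by linear forms in a polynomial ring over $\mathbb Q$, then
$$I_1\cdots I_a=\bigcap_{\emptyset\ne A\subseteq[a]}\Big(\sum_{i\in A}I_i\Big)^{|A|}.$$

## 2. Box algebras and nil algebras

### 2.1. Conventions

Following Szegedy [19], we work in an ultraproduct. Let $N$ be an infinite nonstandard prime and let $\mathbb F={}^*\mathbb Z/N\,{}^*\mathbb Z$, a field of characteristic zero. A *space* is $V=V_{\mathbb Q}\otimes\mathbb F$ with $\dim V_{\mathbb Q}<\infty$, equipped with its Loeb probability measure. Subspaces and linear maps are always defined over $\mathbb Q$. Translations $\tau_hf=f(\cdot+h)$ may use any $h\in V$.

All $\sigma$-algebras are taken modulo null sets. We write $f\in\mathcal X$ if $f$ is $\mathcal X$-measurable. We say that $f$ *correlates with* $\mathcal X$ if $\mathbb E(f\mid\mathcal X)\ne0$, and otherwise write $f\perp\mathcal X$. A function correlates with a join exactly when it has nonzero integral against a finite product of functions from the individual algebras. Complex functions are bounded unless stated otherwise. We put $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$.

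We use Fubini's theorem for Loeb measures freely. To *freeze* a variable is to fix its value outside the relevant null sets. This can be done so that a given nonzero integral stays nonzero. A function that is almost everywhere invariant under each translation is constant.

Call an algebra $\mathcal L$ on $V$ *definable* if there are increasing internal families $\mathcal L_m$ of $m$-bounded functions, closed under multiplication by unit scalars, whose standard parts form a dense subset of $L^2(\mathcal L)$. For a space $Y$, let $\mathcal L^Y$ be generated by the standard parts of the internal functions on $Y\times V$ whose fibres all lie in a single $\mathcal L_m$. For integrable $F$,
$$\mathbb E(F\mid\mathcal L^Y)(y,\cdot)=\mathbb E(F(y,\cdot)\mid\mathcal L)\quad\text{for a.e. }y.\tag{2.1}$$
Indeed, almost every fibre of an $\mathcal L^Y$-measurable function is $\mathcal L$-measurable. If $F$ is bounded and $F\perp\mathcal L^Y$, choose internally in each fibre a member of $\mathcal L_m$ that nearly maximizes the real part of the correlation. This shows that almost every fibre of $F$ is orthogonal to $\mathcal L$. Truncation gives the integrable case.

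Finite joins of definable algebras are definable, and $\mathcal L\mapsto\mathcal L^Y$ commutes with such joins.

### 2.2. Box algebras

Let $\mathbf H$ be a tuple of subspaces of $V$. Let $\pi:V\times\prod H_i\to V$ be the sum map, and let $\mathcal B$ be generated by the functions that omit one of the variables $h_i$. Define $\mathcal Z(\mathbf H)$ by
$$f\in\mathcal Z(\mathbf H)\iff f\circ\pi\in\mathcal B.$$
The usual box norm argument gives $\|f\|_{\mathbf H}=0\iff f\circ\pi\perp\mathcal B$. Since $\mathbb E(f\circ\pi\mid\mathcal B)$ is $\ker\pi$-invariant, we obtain
$$\|f\|_{\mathbf H}=0\iff f\perp\mathcal Z(\mathbf H).$$

The algebra $\mathcal Z(\mathbf H)$ is translation-invariant. By monotonicity of the norms, it grows when we append a subspace or shrink one. By the Gowers–Cauchy–Schwarz inequality, it contains the *dual functions*
$$D(x)=\mathbb E_{h\in\prod H_i}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}f_\omega(x+\omega\cdot h).$$

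**Lemma 2.1.** Let $\mathcal X$ be translation-invariant. Then $\mathcal X\wedge\mathcal Z(\mathbf H)$ is generated by the dual functions with all $f_\omega\in\mathcal X$. If $f\in\mathcal X$, then $\mathbb E(f\mid\mathcal Z(\mathbf H))\in\mathcal X$.

*Proof.* These dual functions generate an algebra $\mathcal W\subseteq\mathcal X\wedge\mathcal Z(\mathbf H)$. For $f\in\mathcal X$, the function $f-\mathbb E(f\mid\mathcal W)$ is orthogonal to its own dual function, so it has norm zero. Hence $\mathbb E(f\mid\mathcal Z(\mathbf H))=\mathbb E(f\mid\mathcal W)$. ∎

Let $\mathcal L\subseteq\mathcal X$ be translation-invariant. Say that $\mathcal X$ is *$H$-separable over $\mathcal L$* if for each $f\in\mathcal X$ there is a countably generated $\mathcal Y\subseteq\mathcal X$ with $\tau_hf\in\mathcal L\vee\mathcal Y$ for all $h\in H$. Applying the definition to generators of $\mathcal Y$ shows that $H$-separability and $H'$-separability together imply $(H+H')$-separability.

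**Lemma 2.2.** Suppose that $\mathcal X$ is generated by functions $D$ satisfying
$$\tau_hD=\mathbb E_wF_w\,l_{w,h}\qquad(h\in H),$$
where $F$ and $l$ are bounded and jointly measurable, and $l_{w,h}\in\mathcal L$ for a.e. $(w,h)$. Then $\mathcal X$ is $H$-separable over $\mathcal L$.

*Proof.* Replace $\mathbb E_w$ by an average over $2^j$ random samples. The mean square error, averaged over $h$, is $O(2^{-j})$. Fix samples achieving this for each $j$, and let $\mathcal Y$ be generated by the corresponding functions $\mathbb E(F_w\mid\mathcal X)$. Then $\tau_hD\in\mathcal L\vee\mathcal Y$ for a.e. $h$.

This almost-everywhere version of separability passes to all functions in $\mathcal X$. Applying it twice gives the full version, because every $h$ is a sum of elements of any two conull sets. ∎

The next lemma is a form of the concatenation theorem of Tao and Ziegler [20].

**Lemma 2.3.** We have $\mathcal Z(\mathbf H)\wedge\mathcal Z(\mathbf H')\subseteq\mathcal Z(\mathbf J)$ for some tuple $\mathbf J$ whose members all have the form $H_i+H'_j$.

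*Proof.* Induct on the total length, taking $\mathcal Z(\emptyset)$ to be trivial. Let $\mathcal X$ be the left side. Let $\mathcal L$ be the join of the two intersections obtained by deleting $H_1$ or $H_1'$. By induction, $\mathcal L\subseteq\mathcal Z(\mathbf J)$ for a nonempty tuple $\mathbf J$ of the required form.

Let $D$ be an $\mathbf H$-dual function with inputs in $\mathcal X$, and let $h\in H_1$. The substitution $w=h+h_1$ puts $\tau_hD$ in the form of Lemma 2.2. Here $F_w=\tau_wf_{(1,0,\dots,0)}$, and $l_{w,h}$ is a dual function for $(H_2,\dots,H_k)$ with inputs in $\mathcal X$. By Lemma 2.1 and symmetry, $\mathcal X$ is therefore $H$-separable over $\mathcal L$, where $H=H_1+H_1'$.

Suppose that $\|u\|_{\mathbf J,H}=0$. For any $F$, Gowers–Cauchy–Schwarz gives $\|F\tau_hu\|_{\mathbf J}=0$ for a.e. $h\in H$. So for countably generated $\mathcal Y$ we have $\tau_hu\perp\mathcal L\vee\mathcal Y$ for a.e. $h$. Hence $\int uf=\int\tau_hu\,\tau_hf=0$ for every $f\in\mathcal X$. Thus $\mathcal X\subseteq\mathcal Z(\mathbf J,H)$. ∎

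### 2.3. Nil algebras

Put $\mathcal N_{H,s}=\mathcal Z(H,\dots,H)$, with $s+1$ copies, and $\mathcal N_H=\bigvee_s\mathcal N_{H,s}$. Write $\mathcal N$ when $H$ is the whole ambient space. Lemmas 2.1 and 2.3 give
$$\mathcal N_H\wedge\mathcal N_{H'}=\mathcal N_{H+H'}.\tag{2.2}$$

Write $V=Y\times H$ and identify $H$ with $\{0,\dots,N-1\}^m$. An *orbit of degree $s$* is a map $(y,x)\mapsto\operatorname{st}(g_y(x)\Gamma)$, where $G/\Gamma$ is a standard nilmanifold of degree $s$ and $(g_y)$ is an internal family of polynomial sequences. By (I1) and (2.1), the algebra $\mathcal N_{H,s}$ is definable, is determined fibre by fibre, and is generated by the functions of $y$ and the orbits of degree $s$.

We repeatedly use two rules.

- If $\pi$ is a surjective affine map whose linear part sends $H'$ into $H$, then pullback by $\pi$ sends $\mathcal N_{H,s}$ into $\mathcal N_{H',s}$. This follows by pulling back dual functions.
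- If $f\in\mathcal N_{H,s}$ on $V_1\times V_2$, then $f(\cdot,t)\in\mathcal N_{H\cap V_1,s}$ for a.e. $t$. This follows from monotonicity and (2.1).

Together they cover non-surjective substitutions $x\mapsto Lx+t$, for a.e. $t$.

Our main theorem is the following.

**Theorem 2.4.** For every tuple $\mathbf H$ of subspaces of a space $V$,
$$\mathcal Z(\mathbf H)=\mathcal S(\mathbf H):=\bigvee_{\emptyset\ne A\subseteq[k]}\mathcal N_{H_A,|A|-1}.$$

The inclusion $\supseteq$ is monotonicity. Theorem 1.1 follows by taking an ultralimit of counterexamples. A failure of part 1 gives $f\perp\mathcal S(\mathbf H)$ with $\|f\|_{\mathbf H}>0$. A failure of part 2 gives a function of norm zero that correlates with $\mathcal S(\mathbf H)$.

## 3. Cochains with nil coboundary

A *$p$-cochain* on an abelian group $K$ is a function $K^{p+1}\to\mathbb T$ invariant under diagonal translation. Its coboundary $\delta c$ is the alternating sum over omitted variables.

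**Proposition 3.1.** Let $K=\mathbb F^m$ and $n\ge2$. Let $c$ be a measurable $(n-1)$-cochain on $K$ with $\delta c\in\mathcal N$. Then $c$ is measurable with respect to the join of $\mathcal N$ and the $K$-invariant functions that omit a variable.

The plan is to transfer $\delta c$ to a simplicial nilmanifold and find a piecewise polynomial representative there. In this section, subscripts on groups denote simplicial degree.

### 3.1. Small cocycles

A *model* is a quotient $X_\bullet=G_\bullet/\Gamma_\bullet$ of a simplicial group by a simplicial subgroup, with $G_0$ trivial, of one of two kinds.

- In a *nil model*, each $G_p$ is a connected, simply connected nilpotent Lie group, $\Gamma_p$ is a lattice, and the structure maps are continuous.
- In a *finite model*, $G_p=A^{p+1}/A$ for a finite abelian group $A$, and $\Gamma_p$ is trivial.

Cochains on a model are Borel maps $X_p\to\mathbb T$, and identities between them hold everywhere. Write $|z|$ for the mean of $\|z\|_{\mathbb R/\mathbb Z}$.

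For a nonempty finite ordered set $S$, write $G(S)$ and $X(S)$ for the simplices with vertex set $S$. If $\emptyset\ne\theta\subseteq S$, restriction to $\theta$ is split by a degeneracy. Each fibre of $X(S)\to X(\theta)$ is therefore a compact orbit of the kernel of $G(S)\to G(\theta)$, with a unique invariant probability measure. This defines *random extensions* of a simplex. Extending in stages gives the same law.

Both $G_\bullet$ and $X_\bullet$ are Kan complexes. So any map into them from a contractible subcomplex of a simplex extends to the simplex. Apply this to the union of the faces $S$ and $\theta\cup\{w\}$ of $S\cup\{w\}$. It shows that $\ker(G(S\cup w)\to G(S))$ maps onto $\ker(G(\theta\cup w)\to G(\theta))$. Hence, for every $x\in X(S)$,
$$\text{a random extension of }x\text{ to }S\cup w\text{ restricts to a random extension of }x|_\theta\text{ to }\theta\cup w.\tag{3.1}$$

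For compact groups, a statement like the following is due to Austin and Moore [4].

**Lemma 3.2.** For $p\ge1$ and $\varepsilon>0$ there is $\eta>0$ such that, on any model, every $p$-cocycle $z$ with $|z|<\eta$ equals $\delta u$ for some $u$ with $|u|<\varepsilon$.

*Proof.* Fix a small $\beta>0$. Call a $p$-simplex *bad* if $\|z\|\ge\beta$ there. For a simplex $y$ of dimension at most $p$, let $b(y)$ be the probability that a random extension of $y$ to a $p$-simplex, with new vertices placed last, is bad. Since $X_0$ is a point, every vertex has $b\le\eta/\beta$.

For $i\le p$ we extend each $\sigma\in X_i$ to a simplex $\hat\sigma$ on
$$S_i=\{0,\dots,i\}\sqcup\{w_\theta:\emptyset\ne\theta\subseteq\{0,\dots,i\}\},$$
compatibly with faces. Order the original vertices first, then the $w_\theta$ by size and lexicographically.

Suppose this is done in lower dimensions. The simplex $\sigma$ and the extensions of its proper faces are defined on a contractible subcomplex: it deformation retracts to the original simplex by moving each $w_\theta$ to a vertex of $\theta$. Extend to the full simplex on $S_i\setminus\{w\}$, where $w$ is the last vertex, and then add $w$ at random. By (3.1) and Markov's inequality, with probability at least $1/2$ we have
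$$b(\hat\sigma|_{\theta\cup w})\le C\,b(\hat\sigma|_\theta)\quad\text{for all }\theta\subseteq S_i\setminus\{w\}\text{ with }1\le|\theta|\le p,\tag{3.2}$$
where $C=C(p)$. Choose such an extension. Both choices can be made Borel in $\sigma$, by uniformization for compact sections and for sections of positive measure [15, §18].

Barycentric subdivision, with $w_\theta$ as the barycentre of $\theta$, now gives a chain map $\operatorname{sd}$ and a homotopy $h$ with $\mathrm{id}-\operatorname{sd}=\partial h+h\partial$. The simplices in $\operatorname{sd}\sigma$ are flags $(w_{\theta_0},\dots,w_{\theta_j})$ with $\theta_0\subsetneq\dots\subsetneq\theta_j$. Each simplex in $h\sigma$ consists of a nonempty subset of $\theta_0$ followed by such a flag. We have
$$z=z\circ\operatorname{sd}+\delta(z\circ h).$$

If $C^p\eta/\beta<1$, then (3.2) shows that no flag is bad. So $z\circ\operatorname{sd}$ is everywhere $O_p(\beta)$, and for small $\beta$ it lifts to a real cocycle $\tilde z$ of that size. Averaging $\delta\tilde z(\sigma,w)=0$ over $w$ and using (3.1) gives $\tilde z=\delta v$, where $v=(-1)^p\mathbb E_w\tilde z(\cdot,w)=O_p(\beta)$.

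Finally, let $\sigma\in X_{p-1}$. If every nonempty face of $\sigma$ has $b<C^{-p}$, then no simplex of $h\sigma$ is bad. This condition fails with probability $O_p(\eta/\beta)$. Thus $u=v+z\circ h$ satisfies $|u|=O_p(\beta+\eta/\beta)$. Choose $\beta$ and then $\eta$. ∎

### 3.2. Polynomial representatives

Polynomials on a nilpotent Lie group are taken in exponential coordinates, or equivalently in Mal'cev coordinates. Let $\operatorname{Int}(\Gamma)$ be the group of integer-valued polynomials on a lattice $\Gamma$. In Mal'cev coordinates it has a basis of products of binomial coefficients.

**Lemma 3.3.**

(a) For any abelian group $A$, the inclusion $\operatorname{Int}(\Gamma^\bullet)\otimes A\to\operatorname{Map}(\Gamma^\bullet,A)$ of bar complexes is a quasi-isomorphism.

(b) Let $D_\bullet$ be a countable simplicial set. Let $V_\bullet$ be a simplicial real vector space with finite-dimensional terms and $V_0=0$. Then $\operatorname{Map}(D_\bullet,\mathbb Z)\to\operatorname{Borel}(D_\bullet\times V_\bullet,\mathbb Z)$ is a quasi-isomorphism.

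(c) Let $c$ be a $p$-cochain on $\mathbb Z^m$, $p\geq1$, such that $\delta c$ is a real polynomial of degree at most $l$, modulo $1$. Then $c=\delta a+Q \pmod 1$ for a cochain $a$ and a real polynomial $Q$ of degree $O_{p,m,l}(1)$.

*Proof.* (a) Let $\gamma$ be the last Mal'cev generator, which is central. The operator $\gamma-1$ is surjective on $\operatorname{Int}(\Gamma)\otimes A$, with kernel $\operatorname{Int}(\Gamma/\langle\gamma\rangle)\otimes A$. By the Hochschild–Serre spectral sequence and induction, $\operatorname{Int}(\Gamma)\otimes A$ is $\Gamma$-acyclic for every trivial module $A$.

After a change of variables, every term of the homogeneous resolution $\operatorname{Int}(\Gamma^{\bullet+1})\otimes A$ of $A$ has this form. Its inclusion in the standard resolution is thus a map of acyclic resolutions.

(b) Choose a simplicial vector space $W_\bullet$ with finite-dimensional terms and $\pi_iW=\pi_{i+1}V$. By the Dold–Kan correspondence over $\mathbb R$, the diagonal of the nerve $(p,q)\mapsto W_p^q$ is linearly homotopy equivalent to $V_\bullet$. By the Eilenberg–Zilber theorem, the cohomology in question is that of the double complex $\operatorname{Borel}(D_p\times W_p^q,\mathbb Z)$. By (I3), its cohomology in the $q$-direction is $\operatorname{Map}(D_p,\mathbb Z)$, concentrated in degree zero.

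(c) The integer polynomial bar complex of $\mathbb Z^m$ consists of free abelian groups. By (a), its cohomology is free and finitely generated. So it has a linear operator $h$ with $\delta h\delta=\delta$. By (a) with $A=\mathbb T$, the cocycle $\delta c$ is the coboundary of a polynomial, and hence of $h\delta c$. The latter has bounded degree, because the polynomials of degree at most $l$ form a finitely generated group. Finally, the cocycle $c-h\delta c$ is cohomologous to a $\mathbb T$-combination of finitely many fixed polynomial cocycles. ∎

Write $u=\{u\}[u]$, with $\{u\}$ in the Mal'cev fundamental cube and $[u]\in\Gamma$. Call a function $G\times\Gamma^q\to\mathbb T$ *piecewise polynomial* if the cube has a finite semialgebraic partition such that, for $\{u\}$ in each piece, the function is a real polynomial in $(\{u\},[u],\gamma_1,\dots,\gamma_q)$, modulo $1$.

**Lemma 3.4.** Every $n$-cocycle on a nil model, $n\ge1$, is cohomologous to a cocycle whose lift to $G_n$ has the form $P+\delta\psi$. Here $P$ is a real polynomial modulo $1$, and $\psi$ is piecewise polynomial on $G_{n-1}$.

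*Proof.* Identify $(u;\gamma_1,\dots,\gamma_q)$ with the tuple $(u,u\gamma_1,u\gamma_1\gamma_2,\dots)$. Consider the double complexes
$$\mathsf B(A)^{p,q}=\operatorname{Borel}(G_p\times\Gamma_p^q,A),$$
whose $q$-differential is the alternating sum over omitted entries of the tuple.

The piecewise polynomials form a subcomplex $\mathsf{PP}\subseteq\mathsf B(\mathbb T)$. Indeed, for a face map $d$ we have $[du]=[d\{u\}]\,d[u]$, and $[d\{u\}]$ takes finitely many values, on semialgebraic pieces.

Prepending $\{u\}$ to a tuple contracts both $\mathsf B(A)$ and $\mathsf{PP}$ in degrees $q>0$. Each total complex is therefore quasi-isomorphic to its subcomplex of $\Gamma_\bullet$-invariant functions at $q=0$. In particular, $\mathsf B(A)$ computes the Borel cohomology of $X_\bullet$.

Let $\mathsf P\subseteq\mathsf B(\mathbb R)$ consist of the real polynomials, and let $\mathsf I^{p,q}=\operatorname{Int}(\Gamma_p^q)\subseteq\mathsf P^{p,q}$. We make three observations.

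1. The inclusion $\mathsf I\to\mathsf B(\mathbb Z)$ is a quasi-isomorphism. Use Lemma 3.3(a) for fixed $p$. Then use Lemma 3.3(b) for fixed $q$, identifying $G_\bullet$ with its Lie algebra.
2. The complex $\mathsf P$ has no cohomology in positive degrees. By Zariski density, $\mathsf P^{p,q}$ is the space of polynomials on $G_p^{q+1}$. Prepending the identity contracts it to the constants.
3. The map $H^n(\mathsf B(\mathbb R))\to H^n(\mathsf B(\mathbb T))$ is zero. If $z$ is a real cocycle on $X_\bullet$, then $z/l \bmod 1$ is a coboundary for large integers $l$, by Lemma 3.2. Multiply by $l$.

Compare the long exact sequences of $\mathsf I\to\mathsf P\to\mathsf P/\mathsf I$ and $\mathsf B(\mathbb Z)\to\mathsf B(\mathbb R)\to\mathsf B(\mathbb T)$. They show that $H^n(\mathsf P/\mathsf I)\to H^n(\mathsf B(\mathbb T))$ is onto.

Our class is thus represented by a total cocycle whose components are polynomials modulo $1$. Within $\mathsf{PP}$, this cocycle is cohomologous to a $\Gamma_n$-invariant cocycle in bidegree $(n,0)$. The $(n,0)$-component of that relation is the required formula. ∎

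### 3.3. Equidistributed models

A *polynomial map* $g:{}^*\mathbb Z^l\to{}^*G$ is one for which $\log g$ is a polynomial of standard degree. It is a polynomial sequence for a suitable dilation of the lower central series. Call $g$ *periodic* if $g\Gamma$ is $N$-periodic in each coordinate. Call it *equidistributed* if $\operatorname{st}(g(x)\Gamma)$, for $x\in\{0,\dots,N-1\}^l$, has Haar distribution.

The constructions in the next lemma follow Manners [17] and Bergelson–Leibman [5], respectively.

**Lemma 3.5.**

(a) The algebra $\mathcal N$ on $\mathbb F^l$ is generated by periodic orbits.

(b) If $g$ is equidistributed and $\psi$ is piecewise polynomial on $G$, then $\operatorname{st}\psi(g(x))\in\mathcal N$.

*Proof.* (a) Let $\mathbf G$ be the group of polynomial sequences for the given filtration, viewed as maps on $\mathbb R^l$. Let $\boldsymbol\Gamma$ be the lattice of those sending $\mathbb Z^l$ into $\Gamma$. Form the nilpotent group $\mathbf G\rtimes\mathbb R^l$, with $p\,\tau_t=\tau_t\,p(\cdot+t)$, and its lattice $\boldsymbol\Gamma\rtimes\mathbb Z^l$.

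Put $p(t)=g(Nt)$. The map $x\mapsto p\,\tau_{x/N}$ is polynomial and periodic. For $t\in[0,1)^l$, send the coset of $\tau_tp'$ to $p'(0)\Gamma$. This map is well defined, is continuous where $t\in(0,1)^l$, and sends our orbit to $g(x)\Gamma$.

(b) The pieces have null boundaries, so their indicators along the orbit lie in $\mathcal N$. It remains to treat $Q(g(x),[g(x)])$ for a polynomial $Q$ on $G\times G$.

Let $W$ be a finite-dimensional rational space of polynomials on $G$ that contains every $Q(u,\cdot)$ and is invariant under $(u\cdot w)(v)=w(vu)$. The group $W\rtimes G$ is nilpotent, with lattice $(W\cap\operatorname{Int}(\Gamma))\rtimes\Gamma$. The coset of the product $uw$ is that of $\{u\}([u]\cdot w)$. It therefore determines $w([u])\bmod1$, continuously away from the boundary of the cube. Apply this to the polynomial map given by $u=g(x)$ and $w=Q(g(x),\cdot)$. ∎

The next proof is a simplicial version of the factorization argument of [11].

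**Lemma 3.6.** Let $g$ be a periodic polynomial map on $({}^*\mathbb Z^m)^{n+1}$, invariant under diagonal translation. There are a nil model, a standard integer $q\ge1$, and polynomial maps
$$g_p:({}^*\mathbb Z^m)^{p+1}\to{}^*G_p\qquad(p\le n+1)$$
with the following properties. The $g_p$ are periodic, diagonally invariant and equidistributed, and they commute with faces and degeneracies. Moreover, $\operatorname{st}(g(qx)\Gamma)$ is a continuous function of $\operatorname{st}(g_n(x)\Gamma_n)$.

*Proof.* Replacing $g$ by $\{g(0)\}^{-1}g\,[g(0)]^{-1}$, we may assume that $g(0)=1$. Work first in degrees $p\le n+1$. Drop the requirements of equidistribution and $G_0=1$, but require $g_0=1$.

Such data exist. Take one copy of $G$ for each monotone map $a:\{0,\dots,n\}\to\{0,\dots,p\}$, and put $g_p(x)=(g(x\circ a))_a$. Choose data minimizing $\sum\dim G_p$.

Let $R=\mathbb Q\cdot{}^*\mathbb Z\subseteq{}^*\mathbb R$. Consider the rational linear forms $\eta$ on $\operatorname{Lie}G_p$ that kill commutators and for which $\eta(\log g_p)$ has coefficients in $R$. Their common kernels define a rational normal simplicial subgroup $G'_\bullet$.

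Apply a $\mathbb Q$-linear projection ${}^*\mathbb R\to R$ to the coefficients of $\log g_p$, and call the result $\log\gamma_p$. The maps $\gamma_p$ are simplicial and diagonally invariant, because these are rational linear conditions on the coefficients. Also $\gamma_p(0)=1$, and $g_p\gamma_p^{-1}$ takes values in $G_p'$. For a suitable standard $q'$, the maps $\gamma_p(q'x)$ take values in $\Gamma_p$. So $g_p(q'x)\gamma_p(q'x)^{-1}$ gives admissible data in $G'_\bullet$. By minimality, every such form $\eta$ is zero. In particular, $G_0$ is trivial.

Suppose that some $g_p$ is not equidistributed. By periodicity, the maps $g_p(\lambda x)$, for $\lambda=1,2,\dots$, all have the same distribution. Apply (I2) to each. A $\mathbb T$-valued $N$-periodic polynomial of degree less than $N$ that vanishes at $0$ takes values in $\frac1N{}^*\mathbb Z/{}^*\mathbb Z$. So (I2) gives
$$\eta(g_p(\lambda x))=a\cdot x/N\pmod1,$$
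with $(\eta,a)$ in a fixed finite set and $\eta\neq0$. Two values of $\lambda$ share the same pair, which forces $a=0$. By periodicity, $\eta\circ g_p$ is then integer-valued. Its coefficients lie in $R$, a contradiction.

Finally, extend to degrees above $n+1$ by taking the coskeleton. The new groups are subgroups of finite products cut out by equalities of rational homomorphisms. So they are connected and simply connected, and the corresponding $\Gamma_p$ are lattices. ∎

### 3.4. Proof of Proposition 3.1

Let $\mathcal L$ be the join in the statement. It suffices to approximate $c$ arbitrarily well in mean by $\mathcal L$-measurable functions. Below, "small" means tending to $0$ with the first approximation error. This is uniform in the model, by Lemma 3.2.

As a function of the differences $x_i-x_0$, the cocycle $\delta c$ lies in $\mathcal N$. Approximate it by a Borel function of a periodic orbit and apply Lemma 3.6. Dilation by $q$ preserves both the measure and $\mathcal L$, so we may replace $c$ by $c(q\,\cdot)$.

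Write $\pi_p=\operatorname{st}(g_p\Gamma_p)$. There is now a cochain $F$ on $X_n$ with $|\delta c-F\circ\pi_n|$ small. Equidistribution makes $|\delta F|$ small. By Lemma 3.2, after a small change we may assume that $F$ is a cocycle. By Lemma 3.4,
$$F=F'+\delta\beta,\qquad F'=P+\delta\psi\ \text{ on }G_n.$$

The function $\rho(x)={}^*F'(g_n(x)\Gamma_n)$ is an exact internal cocycle on $K$. Since $F'$ is continuous almost everywhere, $\operatorname{st}\rho=F'\circ\pi_n$ almost everywhere.

Let $c_1$ be an internal cochain lifting $c-\beta\circ\pi_{n-1}$. Then $\delta c_1-\rho$ is a small internal cocycle. Transfer Lemma 3.2 for finite models. After a small change of $c_1$, we have $\delta c_1=\rho$ everywhere.

Pull back to ${}^*\mathbb Z^m$. There $\delta(c_1-\psi\circ g_{n-1})=P\circ g_n$. By transfer of Lemma 3.3(c),
$$c_1=\psi\circ g_{n-1}+Q+\delta a,$$
where $a$ is an internal cochain and $Q$ is a polynomial of standard degree.

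Restrict to coordinates in $\{0,\dots,N-1\}$ and take standard parts. The first term lies in $\mathcal N$ by Lemma 3.5(b), and the second is an orbit in $\mathbb T$. Each term of $\delta a$ omits a variable and depends only on integer differences of the others. These differences are determined by their residues modulo $N$ and by the order relations among the coordinates. Those relations are $\mathcal N$-measurable, so $\operatorname{st}c_1\in\mathcal L$. Since $\beta\circ\pi_{n-1}\in\mathcal N$, the proof is complete. ∎

## 4. Invariant functions on a simplex

Let $K\le E$ be spaces, and fix a linear projection $\kappa:E\to K$. For a finite set $T$, let $K$ act diagonally on $E^T$. We use the following algebras.

- $\mathcal B_T$ consists of the functions of $x_T$, and $\mathcal I_T$ of the $K$-invariant ones.
- $\mathcal B_{<T}$ and $\mathcal I_{<T}$ are their joins over proper subsets of $T$.
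- $\mathcal L_T=\mathcal I_{<T}\vee(\mathcal N\wedge\mathcal I_T)$.

Here $\mathcal N\wedge\mathcal I_T$ is the nil algebra of $E^T/K$, so $\mathcal L_T$ is definable and translation-invariant. Averaging over $K$ shows that every invariant function in $\mathcal I_{<T}\vee\mathcal N$ lies in $\mathcal L_T$.

**Theorem 4.1.** Let $T\neq\emptyset$. If $f\in\mathcal I_T$ correlates with $\mathcal B_{<T}\vee\mathcal N$, then it correlates with $\mathcal L_T$.

We first prove an exact version.

**Lemma 4.2.** Let $n\ge2$, and let $\varphi:E^n\to\mathbb T$ be $K$-invariant. Suppose that $\varphi=\nu+\sum_{i=1}^nb_i$, where $\nu\in\mathcal N$ and $b_i$ is measurable and omits $x_i$. Then $\varphi\in\mathcal L_{[n]}$.

*Proof.* For generic $w\in E$, put $\varphi'(x)=\varphi(\kappa x_1+w,x_2,\dots,x_n)$. This function is invariant and has a decomposition of the same kind, with the same $b_1$. Thus
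$$\varphi-\varphi'=\nu'+\sum_{i\ge2}b_i'.$$
Translate all variables by $-\kappa x_1-w'$, for generic $w'\in K$. The left side is unchanged, and every term on the right becomes $\mathcal L_{[n]}$-measurable. So we may replace $\varphi$ by $\varphi'$. Doing this for each variable reduces us to the case $E=K$.

After a generic translation of $K^n$, the hypotheses remain valid under every substitution that identifies some of the variables. Let $R_i$ be the substitution $x_i:=x_{i+1}$, and put
$$\Pi=(1-R_1)\cdots(1-R_{n-1}).$$
This is the usual normalization projection. Its image consists of the functions that vanish whenever two consecutive variables agree. Its kernel consists of the sums of functions that omit a variable other than the last. Both classes are preserved by $\delta$, so $\Pi$ commutes with $\delta$.

Each term of $\delta b_i$ omits a variable other than the last, so $\delta\Pi b_i=0$. Hence $\delta\Pi\varphi=\delta\Pi\nu\in\mathcal N$, and Proposition 3.1 gives $\Pi\varphi\in\mathcal L_{[n]}$. Finally, $\varphi-\Pi\varphi$ is a sum of invariant functions that each omit a variable. ∎

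The next lemma is a version of the Mackey–Furstenberg–Zimmer theory of compact extensions.

**Lemma 4.3.** Let $\mathcal L$ be a definable, translation-invariant algebra on a space $V$. Call a measurable map $\Psi$ from $V$ to a Polish group *equivariant* if $(\tau_h\Psi)\Psi^{-1}\in\mathcal L$ for all $h\in V$.

(a) If $\Psi$ is equivariant, there is a compact subgroup $C$ such that the conditional law of $\Psi$ given $\mathcal L$ is Haar measure on $\Psi C$.

(b) Let $\mathcal X=\mathcal L\vee\mathcal Y$ be translation-invariant, with $\mathcal Y$ countably generated. Then $\mathcal X\subseteq\mathcal L\vee\sigma(\Psi)$ for an equivariant map $\Psi$ into a compact metrizable group, where $\Psi$ is Haar distributed and independent of $\mathcal L$.

*Proof.* (a) Let $m_x$ be the conditional law. The measure $\Psi(x)^{-1}m_x$ is a translation-invariant function of $x$, so it equals a constant $m$. Since $m_x$ is the conditional law of $\Psi$, we have $um=m_x$ for $m_x$-almost every $u$. Thus $m$ is carried by its left stabilizer $C$, a closed subgroup. If $Q$ is compact and $m(Q)>1/2$, then $C\subseteq QQ^{-1}$. So $C$ is compact and $m$ is its Haar measure.

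(b) Conditional Gram–Schmidt gives a basis $\Phi=(\Phi_a)$ of the $\mathcal L$-module $L^2(\mathcal X)$ with $\mathbb E(\Phi_a\overline{\Phi_b}\mid\mathcal L)=1_{a=b}$. Here the local dimension, which is finite or countable, is translation-invariant and hence constant.

We have $\tau_h\Phi=U_h\Phi$, where
$$U_h=\big(\mathbb E(\tau_h\Phi_a\,\overline{\Phi_b}\mid\mathcal L)\big)_{a,b}$$
is an $\mathcal L$-measurable cocycle with values in the unitary group of a separable Hilbert space. This group is Polish in the strong topology. By (2.1), $U_h(x)$ has a jointly measurable version.

For generic $x_0$, put $\Psi_0(x)=U_{x-x_0}(x_0)$. The cocycle identity gives $\tau_h\Psi_0=U_h\Psi_0$ for a.e. $h$. The $h$ with this property form a subgroup, so it holds for all $h$.

By (a), the coset $\Psi_0C$ is $\mathcal L$-measurable. Choose an $\mathcal L$-measurable representative $\lambda$ of it, and put $\Psi=\lambda^{-1}\Psi_0$ and $\Phi'=\lambda^{-1}\Phi$. Then $\Psi$ is equivariant, Haar distributed in $C$, and independent of $\mathcal L$. The new basis satisfies $\tau_h\Phi'=(\tau_h\Psi)\Psi^{-1}\Phi'$.

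By the Peter–Weyl theorem, after a constant change of basis $C$ is block diagonal with finite blocks. In each block, $\Psi^{-1}\Phi'$ is translation-invariant and hence constant. So $\Phi'$ is $\sigma(\Psi)$-measurable. ∎

*Proof of Theorem 4.1.* Induct on $n=|T|$. The case $n=1$ follows by averaging over $K$. Let $T=[n]$ with $n\ge2$, and put
$$\mathcal L=\mathcal L_T,\qquad\mathcal W=\mathcal I_T\wedge(\mathcal B_{<T}\vee\mathcal N).$$
For invariant $f$ we have $\mathbb E(f\mid\mathcal B_{<T}\vee\mathcal N)\in\mathcal W$. So it suffices to prove that $\mathcal W=\mathcal L$. Suppose instead that there is a nonzero $f_0\in\mathcal W$ with $f_0\perp\mathcal L$.

**Step 1: a compact group.** The algebra $\mathcal W$ is generated by the averages
$$D(x)=\mathbb E_{t\in K}(\nu b_1\cdots b_n)(x-t),$$
where $\nu\in\mathcal N$ and $b_i$ omits $x_i$. Let $h$ translate only $x_1$. Substituting $t=\kappa x_1+w$ gives
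$$\tau_hD(x)=\mathbb E_{w\in K}\;b_1(x-\kappa x_1-w)\cdot(\nu b_2\cdots b_n)(x+h-\kappa x_1-w).$$
The second factor lies in $\mathcal L$. By Lemma 2.2, applied to each variable, $\mathcal W$ is $E^n$-separable over $\mathcal L$.

Put $S=\{0,\dots,n\}$. Choose $\nu$ and $b_i$ with $\int f_0\nu\prod b_i\ne0$, and translate their arguments by $-\kappa x_0$. This gives
$$\int_{E^S}\nu'\prod_{j\in S}f_j\ne0,\qquad f_j\in\mathcal I_{S\setminus j},\quad\nu'\in\mathcal N\wedge\mathcal I_S.\tag{4.1}$$
Identify each $E^{S\setminus j}$ with $E^n$. Freezing $x_j$ shows that we may replace $f_j$ by $\mathbb E(f_j\mid\mathcal W)$.

Iterating separability countably many times puts all the $f_j$ in one translation-invariant algebra $\mathcal L\vee\mathcal Y$, with $\mathcal Y$ countably generated. Lemma 4.3(b) gives a map $\Psi:E^n/K\to C$. Write $\Psi_j=\Psi(x_{S\setminus j})$.

**Step 2: an abelian relation.** For $R\subseteq S$ put
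$$\mathcal M_R=(\mathcal N\wedge\mathcal I_S)\vee\bigvee_{T'\subseteq R,\ |T'|<n}\mathcal I_{T'}.$$
Let $i\ne j$, and let $f\in\mathcal I_{S\setminus i}$ satisfy $f\perp\mathcal L_{S\setminus i}$. Then
$$f\perp\mathcal M_S\vee\bigvee_{l\ne i,j}\mathcal I_{S\setminus l}.$$
To see this, substitute $x_i=\kappa x_j+w$ and freeze $w$. Every generator of the algebra on the right becomes $\mathcal L_{S\setminus i}$-measurable. Consequently, any $n$ of the $n+1$ variables $\Psi_j$ are jointly Haar distributed given $\mathcal M_S$.

By Lemma 4.3(a), the conditional law of $(\Psi_j)_{j\in S}$ is Haar measure on a coset of a closed subgroup $C'\le C^S$. This subgroup projects onto any $n$ coordinates. It is proper, since otherwise (4.1) would vanish.

As $n\ge2$, for any $a,b\in C$ the group $C'$ contains elements $(a,*,1,1,\dots)$ and $(b,1,*,1,\dots)$. Their commutator is $([a,b],1,\dots,1)$. The same holds in every coordinate, so $C'$ is normal with abelian quotient.

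Some nontrivial character $(\xi_j)_{j\in S}:C^S\to\mathbb T$ therefore vanishes on $C'$. The projection property forces $\xi_0\ne0$. The functions $\varphi_j=\xi_j(\Psi_j)\in\mathcal I_{S\setminus j}$ satisfy
$$\lambda:=\sum_{j\in S}\varphi_j\in\mathcal M_S,\qquad e(\varphi_0)\perp\mathcal L.\tag{4.2}$$

**Step 3: removing the smaller faces.** Suppose that $\lambda\in\mathcal M_R$ and $v\in R$. We show that, by changing each $\varphi_j$ by an $\mathcal L_{S\setminus j}$-measurable function, we can arrange $\lambda\in\mathcal M_{R\setminus v}$.

Let $I$ range over the nonempty subsets of $R$ with $|I|<n$. Working downwards in $|I|$, choose variables $\zeta_I\in\mathcal I_I$ with values in standard Borel spaces, and invariant nil variables $\nu_S,\nu_I$ on $E^S,E^I$, such that:

- $\lambda$ is a Borel function of $\nu_S$ and the $\zeta_I$;
- the conditional law of $\zeta_I$ given $\mathcal L_I$ is a Borel function of $\nu_I$ and $(\zeta_{I'})_{I'\subsetneq I}$.

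This is possible because each of these objects depends on only countably many generators. Write the conditional law as the law of $Z_I(\nu_I,(\zeta_{I'})_{I'\subsetneq I},u)$, with $Z_I$ Borel and $u$ uniform in $[0,1]$.

Take independent $x^0,x^1\in E^S$ and put $x^\omega=(x_j^{\omega_j})_{j\in S}$. Since each $\varphi_j$ omits a variable,
$$\sum_{\omega\in\{0,1\}^S}(-1)^{|\omega|}\lambda(x^\omega)=0.\tag{4.3}$$
This is a Borel relation between nil variables and the variables $\zeta_I(x_I^\omega)$, which are indexed by the pairs $(I,\omega|_I)$. List those with $\omega|_I=0$ first and the others afterwards, each group in order of increasing $|I|$.

No predecessor of $\zeta_I(x_I^\omega)$ involves all the coordinates of $x_I^\omega$. Freeze the other coordinates and apply the induction hypothesis on $E^I$. It shows that the conditional law of $\zeta_I(x_I^\omega)$, given its predecessors and all nil variables, is the one specified by $Z_I$.

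Thus (4.3) remains true almost surely when the variables with $\omega|_I\ne0$ are replaced, recursively, by values of $Z_I$ at independent uniform variables $u$. Fix these $u$ so that the relation holds almost everywhere. The term $\omega=0$ is still $\lambda(x^0)$. The term $\omega$ now depends only on invariant nil functions of $x^\omega$ and on the $\zeta_I(x_I^0)$ with $\omega|_I=0$.

Substitute $x_i^1=\kappa x_v^0+w_i$ for all $i$, and freeze the $w_i$. A term with $\omega_j=1$ for some $j\ne v$ becomes $\mathcal L_{S\setminus j}$-measurable, and we absorb it into $\varphi_j$. The only other nonzero $\omega$ is the indicator of $v$, and its term lies in $\mathcal M_{R\setminus v}$. This proves the claim.

Repeating the claim gives $\lambda\in\mathcal N$, and we still have $e(\varphi_0)\perp\mathcal L$. Now freeze $x_0$ in $\sum_j\varphi_j=\lambda$. Lemma 4.2 gives $\varphi_0\in\mathcal L$, a contradiction. ∎

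## 5. Lowering degrees

We prove Theorem 2.4 by induction on the largest codimension of the $H_i$. **In Sections 5 and 6, fix $r\ge0$ and assume the theorem, in every space, for tuples whose members all have codimension less than $r$.** For $r=0$ this assumes nothing.

Put
$$\mathcal O_H=\bigvee_{H'\supsetneq H}\mathcal N_{H'},\qquad\mathcal A_r(U)=\bigvee_{H\supseteq U,\ \operatorname{codim}H\le r}\mathcal N_H.$$
Suppose that $\operatorname{codim}H\le r$ and that no member of a tuple $\mathbf J'$ lies in $H$. Then Lemma 2.3 and the induction hypothesis give
$$\mathcal N_{H,s}\wedge\mathcal Z(\mathbf J')\subseteq\mathcal O_H.\tag{5.1}$$

The goal of this section is the following.

**Proposition 5.1.** Let $\mathbf H$ be any tuple of subspaces of $V$, and let $U\le V$. If $u\in\mathcal Z(\mathbf H)$ correlates with $\mathcal A_r(U)$, then it correlates with
$$\mathcal S_U:=\bigvee_{A\neq\emptyset}\big(\mathcal N_{H_A,|A|-1}\wedge\mathcal N_U\big).$$

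### 5.1. Symbols

We use a version of the symbol calculus of [12, Appendix E]. Write $V=Y\times H$ and fix $s\ge1$. Tensor powers refer to the underlying rational spaces.

**Lemma 5.2.** The space $L^2(\mathcal N_{H,s})$ is the closed span of functions $e(\chi)w$, where $w\in\mathcal N_{H,s-1}$ and $\chi:Y\times H\to\mathbb T$ has the following property. For linear maps $L_j:U\to H$ and points $t_j\in H$, each $\chi(y,L_jx+t_j)$ lies in $\mathcal N_{U,s}$. Moreover, for integers $m_j$,
$$\sum_jm_jL_j^{\otimes s}=0\quad\Longrightarrow\quad\sum_jm_j\chi(y,L_jx+t_j)\in\mathcal N_{U,s-1}.$$

*Proof.* For $s=1$, Fourier analysis on each fibre allows us to take $\chi=\operatorname{st}(\xi(y)\cdot x/N)$ with $\xi$ internal.

Let $s\ge2$. Expand functions on $G/\Gamma$ in characters $\xi$ of the vertical torus. For each $\xi$, choose a Borel map $F:G/\Gamma\to\mathbb T$ with $F(zu)=\xi(z)+F(u)$ for $z\in\exp\mathfrak g_s$. Any function of frequency $\xi$ is $e(F)$ times a function on the quotient nilmanifold of degree $s-1$. So the functions $\chi=F(\operatorname{st}(g_y(x)\Gamma))$ have the spanning property.

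After dilating $x$, we may assume that the $L_j$ are integer matrices. Split the box into the polytopes on which reduction of each $L_jx+t_j$ modulo $N$ subtracts a constant. These polytopes are $\mathcal N_{U,1}$-measurable, so we may ignore the reduction. This proves the first assertion.

For the second, suppress $y$ and put
$$g^{(j)}(x)=\{g(t_j)\}^{-1}g(L_jx+t_j)[g(t_j)]^{-1},$$
so that $g^{(j)}(0)=1$. Write $\log g=\sum X_i$. By the Baker–Campbell–Hausdorff formula, the degree $i$ part of $\log g^{(j)}$ is $X_i(L_jx)$ modulo $\mathfrak g_{i+1}$.

Let $W_i$ be the span of the vectors $(p(L_j))_j$, where $p$ ranges over homogeneous polynomials of degree $i$ in the matrix entries. Let $\mathfrak g_i'$ consist of the tuples in $\prod_j\mathfrak g_i$ whose reduction lies in $W_i\otimes(\mathfrak g_i/\mathfrak g_{i+1})$. Since $W_iW_{i'}\subseteq W_{i+i'}$, this is a rational filtration of $\mathfrak g_1'$. The tuple $(g^{(j)})_j$ is a polynomial sequence for it.

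The hypothesis says that $(m_j)$ annihilates $W_s$. So the function $(u_j)\mapsto\sum m_jF(\operatorname{st}\{g(t_j)\}\,u_j)$ is invariant under $\exp\mathfrak g_s'$. The required sum is therefore a Borel function of functions of $y$ and of an orbit of degree $s-1$. ∎

Fix such a $\chi$. By polarization, the group of $S_s$-equivariant linear maps $\theta:U^{\otimes s}\to H^{\otimes s}$ is generated by the maps $L^{\otimes s}$. Lemma 5.2 thus defines an additive map
$$\theta=\sum m_jL_j^{\otimes s}\ \longmapsto\ \chi[\theta]=\sum m_j\chi(y,L_jx),$$
with values taken modulo $\mathcal N_{U,s-1}$-measurable functions. Substituting $x\mapsto Lx+t$, for generic $t$, sends $\chi[\theta]$ to $\chi[\theta L^{\otimes s}]$.

Let $\psi$ represent $\chi[\theta]$, and let $\mathcal W\supseteq\mathcal N_{U,s-1}$ be translation-invariant. Then
$$\mathbb E(e(\psi)\mid\mathcal W)=1_{Y'}(y)\,e(\psi)\quad\text{for some measurable }Y'\subseteq Y.\tag{5.2}$$
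Indeed, a translation in $U$ multiplies $e(\psi)$ and its conditional expectation by the same $\mathcal W$-measurable function. Their ratio is therefore a function of $y$. Conditioning again shows that this ratio is idempotent.

We say that a function is *measurable over $Y'$* with respect to an algebra if its product with $1_{Y'}$ is measurable.

**Lemma 5.3.** Let $H_1,\dots,H_a\le H$, with $a\ge1$. Put $U_0=H\times\prod H_i$, $L_\omega(x,h)=x+\omega\cdot h$, and
$$\theta_0=\sum_{\omega\in\{0,1\}^a}(-1)^{a-|\omega|}L_\omega^{\otimes s}.$$
Suppose that $\chi[\theta_0]$ is $\mathcal O_{U_0}\vee\mathcal N_{U_0,s-1}$-measurable over $Y_1$. Then $\chi$ is measurable over $Y_1$ with respect to
$$\mathcal T=\mathcal O_H\vee\mathcal N_{H,s-1}\vee\bigvee_{\emptyset\ne A\subseteq[a]}\big(\mathcal N_{H_A,|A|-1}\wedge\mathcal N_H\big).$$

*Proof.* Expanding $\theta_0$ shows that its image $J$ is spanned by the pure tensors having factors from $H_1,\dots,H_a$ in $a$ distinct positions. Let $J_A$ be spanned by the pure tensors with at least $|A|$ factors in $H_A$. Then
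$$J=\bigcap_AJ_A.$$
This is the multidegree $(1,\dots,1)$ part of (I4), applied to the ideals generated by $H_i\otimes\mathbb Q^s$ in $\operatorname{Sym}(H\otimes\mathbb Q^s)$.

By semisimplicity of $\mathbb Q[S_s]$, the injection $H^{\otimes s}/J\to\bigoplus_AH^{\otimes s}/J_A$ splits. So there are equivariant maps with
$$\mathrm{id}=\theta+\sum_A\theta_A,\qquad\operatorname{im}\theta\subseteq J,\qquad\theta_A(J_A)=0.$$

Again by semisimplicity, $\theta$ factors through $\theta_0$. It is thus an integer combination of maps $\theta_0L^{\otimes s}$. Generic substitutions $(y,x)\mapsto(y,Lx+t)$ send $\mathcal O_{U_0}$ into $\mathcal O_H$, because the subspaces strictly containing $U_0$ are the $Y'\times U_0$ with $0\neq Y'\le Y$. Hence $\chi[\theta]$ is $\mathcal T$-measurable over $Y_1$.

To handle $\theta_A$, we first find a good representative of the polarization of $\chi$. On $U_1=H^s$ put
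$$\Theta=\sum_{\omega\in\{0,1\}^s}(-1)^{s-|\omega|}\Big(\sum_j\omega_j\mathrm{pr}_j\Big)^{\otimes s}=\sum_{\pi\in S_s}\mathrm{pr}_{\pi1}\otimes\dots\otimes\mathrm{pr}_{\pi s}.$$
Also put
$$\mathcal D=\bigwedge_{I\subseteq[s]}\mathcal N_{H^I,|I|},\qquad D(y,h)=\mathbb E_{x\in H}\Delta_{h_1}\cdots\Delta_{h_s}e(\chi)(y,x).$$

We claim that $D\in\mathcal D$. Freeze $y$ and the $h_j$ with $j\notin I$. Then $D$ has the form $\mathbb E_x\prod_{\omega\in\{0,1\}^I}g_\omega(x+\omega\cdot h_I)$. The squared $L^2$ norm of any such expression is a Gowers inner product of order $|I|+1$. So we may replace each $g_\omega$ by $\mathbb E(g_\omega\mid\mathcal N_{H,|I|})$. The product then lies in $\mathcal N_{H^I,|I|}$ for a.e. $x$, and (2.1) proves the claim.

Next, $\chi[\Theta]\in\mathcal D\vee\mathcal N_{U_1,s-1}$. Apply (5.2) to this algebra, and let $Y''=Y\setminus Y'$. For each $x$, the phase of $\Delta_{h_1}\cdots\Delta_{h_s}e(\chi)(y,x)$ represents $\chi[\Theta]$. So this function is orthogonal to $1_{Y''}D$. Averaging over $x$ gives
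$$0=\int1_{Y''}|D|^2=\|1_{Y''}e(\chi)\|_{H,\dots,H}^{2^{s+1}},$$
with $s+1$ copies of $H$. Since $1_{Y''}e(\chi)\in\mathcal N_{H,s}$, the set $Y''$ is null.

Finally, let $p$ be a projection of $H$ onto $H_A$, and expand $\mathrm{id}=(p+(1-p))^{\otimes s}$. The map $\theta_A$ kills every term containing at least $|A|$ copies of $p$. Write $\theta_A$ as a sum of tensor products of linear maps, compose with the remaining terms, and symmetrize. This expresses $\theta_A$ as a sum of maps $\Theta L^{\otimes s}$, where $L=(L_1,\dots,L_s):H\to H^s$ and fewer than $|A|$ of the $L_j$ are nonzero on $H_A$.

For such an $L$ we have $L(H_A)\subseteq H^I$ with $|I|\le|A|-1$. Generic substitution by $L$ therefore sends $\mathcal D$ into $\mathcal N_{H_A,|A|-1}\wedge\mathcal N_H$. Thus $\chi[\theta_A]\in\mathcal T$. ∎

### 5.2. Proof of Proposition 5.1

Consider relations
$$\int u\,v\prod_{H\in\mathcal F}\phi_H\ne0,\qquad v\in\mathcal S_U,\quad\phi_H\in\mathcal N_{H,s_H},\tag{5.3}$$
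where $\mathcal F$ is a finite set of subspaces containing $U$, each of codimension at most $r$. By hypothesis, there is such a relation with $v=1$.

Choose $H\in\mathcal F$ of least dimension, and put $s=s_H$. We show that we can lower $s$ or remove $H$, while changing only $v$ and adding or changing factors for subspaces strictly containing $H$. Repeating this empties $\mathcal F$, one dimension at a time, and proves the proposition.

Relabel so that $\mathbf J=(H_1,\dots,H_a)$ lists the members of $\mathbf H$ contained in $H$. Let $\mathbf J'$ consist of the other members of $\mathbf H$, together with $s_{H'}+1$ copies of each $H'\in\mathcal F\setminus\{H\}$. No member of $\mathbf J'$ lies in $H$. The product of the factors in (5.3) other than $\phi_H$ lies in $\mathcal Z(\mathbf J,\mathbf J')$.

If $a=0$, replace $\phi_H$ by $\mathbb E(\phi_H\mid\mathcal Z(\mathbf J'))$. This lies in $\mathcal O_H$, by Lemma 2.1 and (5.1), so $H$ can be removed. If $a\ge1$ and $s=0$, absorb $\phi_H$ into $v$.

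Now let $a,s\ge1$. By Lemma 5.2, we may take $\phi_H=e(\chi)w$. Let $Y_0$ be a largest set, modulo null sets, over which $\chi$ is $\mathcal T$-measurable. Put $\phi=1_{Y\setminus Y_0}\phi_H$. It suffices to prove that $\|\phi\|_{\mathbf J,\mathbf J'}=0$. For then we may replace $\phi_H$ by $1_{Y_0}\phi_H\in\mathcal T$, and then by a product of generators of $\mathcal T$.

Suppose that this norm is positive. On $Y\times U_0$, put
$$\Phi(y,x,h)=\Delta_{h_1}\cdots\Delta_{h_a}\phi(y,x).$$
Then $\Phi\in\mathcal N_{U_0,s}$ and $\|\Phi\|_{\mathbf J'}>0$, where $\mathbf J'$ acts on $(y,x)$. If $\mathbf J'$ is empty, we have $\int\Phi>0$ instead. In either case, Lemma 2.1 and (5.1) show that $\Phi$ correlates with $\mathcal O_{U_0}$.

But $\Phi$ is $e(\chi[\theta_0])$ times a function in $\mathcal N_{U_0,s-1}$ that vanishes over $Y_0$. By (5.2), $\chi[\theta_0]$ is therefore $\mathcal O_{U_0}\vee\mathcal N_{U_0,s-1}$-measurable over a set $Y_1\subseteq Y\setminus Y_0$ of positive measure. Lemma 5.3 now contradicts the maximality of $Y_0$. ∎

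## 6. Proof of Theorem 2.4

Let a space $K$ act by translation on spaces $E_t$, $t\in T$, through linear maps $K\to E_t$. Suppose that $T=B\sqcup P$, where for $j\in P$ we have $E_j=K$ with the identity map. Put $\Omega_T=\prod_{t\in T}E_t$.

We use $\mathcal B_T$, $\mathcal I_T$, $\mathcal B_{<T}$ and $\mathcal I_{<T}$ as in Section 4. We regard $K^P$, and the image of the diagonal $K$, as subspaces of $\Omega_T$. Put
$$d(B)=\dim(\Omega_B/K)=\operatorname{codim}(K+K^P).$$
If $C\subseteq B$, then $d(C)\le d(B)$.

**Proposition 6.1.** Suppose that $P\ne\emptyset$ and $d(B)\le r$. If $f\in\mathcal I_T$ correlates with $\mathcal B_{<T}\vee\mathcal A_r(K^P)$, then it correlates with $\mathcal I_{<T}\vee(\mathcal N_{K^P}\wedge\mathcal I_T)$.

We induct on $|B|$, for all $P$ at once. The following lemma, in which $P$ may be empty, trades a variable in $B$ for a new copy of $K$.

**Lemma 6.2.** Suppose that, for every $C\subsetneq B$, we have $d(C)\le r$ and Proposition 6.1 holds for $C$. If $f\in\mathcal I_T$ correlates with $\mathcal B_{<T}\vee\mathcal A_r(K+K^P)$, then it correlates with
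$$\mathcal I_{<T}\vee\bigvee_{j\in P}\mathcal B_{T\setminus j}\vee\mathcal A_r(K+K^P).$$

*Proof.* Start with $\int f\nu\prod_tb_t\ne0$, where $b_t$ omits $x_t$ and $\nu\in\mathcal A_r(K+K^P)$. Add a variable $x_\infty\in K$, put $P'=P\cup\{\infty\}$, and translate all the old variables by $-x_\infty$. This leaves $f$ unchanged and makes the other factors $K$-invariant. We obtain a relation
$$\int_{\Omega_{B\cup P'}}f\,a\,\nu\prod_{C\in\mathcal C}b_C\ne0\tag{6.1}$$
of the following form:

- $\nu\in\mathcal A_r(K+K^{P'})$;
- $a$ is a product of functions in $\mathcal I_{<T}$ and functions that omit some $x_j$ with $j\in P$;
- $\mathcal C$ is a family of proper subsets of $B$, and $b_C\in\mathcal I_{C\cup P'}$.

Take $C\in\mathcal C$ of largest size. After freezing $x_{B\setminus C}$, the functions $f$, $a$ and $b_{C'}$ for $C'\ne C$ lie in $\mathcal B_{<(C\cup P')}$. The function $\nu$ then lies in $\mathcal A_r(K^{P'})$, since freezing does not increase codimension. By Proposition 6.1 for $C$, we may therefore replace $b_C$ in (6.1) by its conditional expectation on
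$$\mathcal I_{<(C\cup P')}\vee(\mathcal N_{K^{P'}}\wedge\mathcal I_{C\cup P'}).$$
We may then replace it by a product of generators of this algebra, and we distribute the factors as follows.

- By (2.2), the nil factor lies in $\mathcal N_H$ for $H=K+K^{P'}+\Omega_{B\setminus C}$. This subspace has codimension $d(C)\le r$, so we absorb the factor into $\nu$.
- An invariant factor that omits a variable of $P'$ is absorbed into $a$.
- An invariant factor that omits $i\in C$ is absorbed into $b_{C\setminus i}$.

This removes $C$ and introduces only smaller sets. So we can empty $\mathcal C$. Freezing $x_\infty$ gives the conclusion. ∎

*Proof of Proposition 6.1.* For some $b\in\mathcal B_{<T}$, the function $fb$ correlates with $\mathcal A_r(K^P)$. It lies in the box algebra of the tuple $(K,(E_t)_{t\in T})$. Apply Proposition 5.1 with $U=K^P$.

A resulting factor whose index set omits $K$ lies in $\mathcal B_{<T}$. One whose index set includes $K$ lies in $\mathcal N_K\wedge\mathcal N_{K^P}=\mathcal N_{K+K^P}$. As $d(B)\le r$, the hypothesis of Lemma 6.2 holds. Hence, for some $a\in\mathcal I_{<T}$, the invariant function $f'=fa$ correlates with
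$$\bigvee_{j\in P}\mathcal B_{T\setminus j}\vee\mathcal N_{K^P}.$$

Write $K=K_0\oplus K_1$, where $K_0$ is the kernel of $K\to\Omega_B$. Choose a complement $Y$ to the image of $K_1$ in $\Omega_B$. Then
$$\Omega_T=(Y\times K^P)\oplus K_1.$$
Freeze the $K_1$-coordinate, on which $f'$ does not depend. On each fibre $\{y\}\times K^P$, apply Theorem 4.1 to the pair $K_0\le K$. By (2.1), $f'$ correlates on $Y\times K^P$ with a product of $K_0$-invariant functions, each of which omits some $x_j$, $j\in P$, or lies in $\mathcal N_{K^P}$.

Extend these functions to $\Omega_T$ by $K_1$-invariance. The $K_1$-coordinate of a point depends only on $x_B$, so each extension still omits its variable or lies in $\mathcal N_{K^P}$. The extensions are $K$-invariant, as required. ∎

*Proof of Theorem 2.4.* Let every $H_i$ have codimension at most $r$. By (2.1), applied to the cosets of $\sum H_i$, we may assume that $V=\sum H_i$. Suppose that $f\in\mathcal Z(\mathbf H)$ is nonzero and $f\perp\mathcal S(\mathbf H)$.

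Take $B=[k]$, $P=\emptyset$ and $E_i=H_i$, and let $K$ be the kernel of $\Omega_B\to V$. For $C\subsetneq B$,
$$d(C)=\dim(V/H_{B\setminus C})\le r.$$
The pullback of $f$ is $K$-invariant and has positive box norm, so it correlates with $\mathcal B_{<B}$. By Lemma 6.2, it correlates with $\mathcal I_{<B}\vee\mathcal A_r(K)$. This algebra equals $\mathcal A_r(K)$, because $\mathcal I_{B\setminus i}=\mathcal N_{K+E_i,0}$.

Write $\Omega_B\cong V\times K$ and freeze the $K$-coordinate. We find that $f$ correlates with $\mathcal A_r(0)$ on $V$. By Proposition 5.1 with $U=0$, it correlates with $\mathcal S(\mathbf H)$, a contradiction. This completes the induction on $r$, and proves Theorems 2.4 and 1.1. ∎

## 7. Proof of Theorem 1.2

Passing from a finitary inverse theorem to an ergodic extension follows the strategy of Leng [16]. The last step is Austin's construction of sated extensions [2].

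Write $\mathsf S_{\boldsymbol\Lambda}(X)=\bigvee_AZ_{\Lambda_A,|A|-1}(X)$. By monotonicity of the seminorms, this factor is contained in $Z(\boldsymbol\Lambda)$. It can only grow on passing to an extension.

**Lemma 7.1.** If $\|f\|_{\boldsymbol\Lambda}>0$, then $f$ correlates with $\mathsf S_{\boldsymbol\Lambda}(X')$ in some extension $X'$ of $X$.

*Proof.* The case $k=1$ is trivial. Let $k\ge2$ and $|f|\le1$. The quantity $\|f\|_{\boldsymbol\Lambda}^{2^k}$ is a mean over $h\in\Lambda_i$ of nonnegative terms, namely powers of seminorms of $\Delta_hf$. So it stays positive when $\Lambda_i$ is enlarged by finite index. This enlargement can only shrink $\mathsf S_{\boldsymbol\Lambda}$. We may thus assume that $\Lambda_i=H_i\cap\mathbb Z^d$ for rational subspaces $H_i$.

For a small fixed $c>0$, define $f_x$ on $\mathbb F_N^d$ by $f_x(n)=f(T^nx)$ on $[0,cN)^d$, and by $0$ elsewhere. Every $\mathbf H$-cube in this box is an integer cube with sides $h_i\in\Lambda_i$. The number of such cubes with given sides is $N^dW(h/N)+O(N^{d-1})$, where $W\ge0$ is continuous and compactly supported, with $W(0)>0$. Convergence along all Følner sequences therefore gives
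$$\int\|f_x\|_{\mathbf H}^{2^k}\,d\mu(x)\longrightarrow c'\,\|f\|_{\boldsymbol\Lambda}^{2^k}\qquad\text{for some }c'>0.$$

So Theorem 1.1 applies to $f_x$, with a fixed $\alpha$, for a set of $x$ whose measure is bounded below. For those $x$, choose functions $\phi_{A,x}$ of bounded complexity with $\operatorname{Re}\mathbb E f_x\prod_A\phi_{A,x}$ bounded below. Choosing them from a finite net makes the choice measurable. For other $x$, set them equal to $0$. Extend them periodically to $\mathbb Z^d$.

Choose $x$ according to $\mu$ and $n$ uniformly in $[0,cN)^d$. Consider the law of
$$\big(T^nx,\ (\phi_{A,x}(n+\cdot))_A\big)\in X\times\prod_A\mathbb D^{\mathbb Z^d},$$
where $\mathbb D$ is the closed unit disc. Its first marginal is $\mu$. A subsequential limit is invariant and so defines an extension $X'$. Let $\Phi_A$ be the coordinate at $0$ in the $A$-th factor. Then $\int f\prod_A\Phi_A\ne0$.

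It remains to show that $\Phi_A\in Z_{\Lambda,|A|-1}$ for $\Lambda=H_A\cap\mathbb Z^d$, which contains $\Lambda_A$. Fix a box $Q_R$ of side $R$ in $\Lambda$. Wrap-around modulo $N$ affects $n+Q_R$ with probability $O(R/N)$. So almost surely $(\Phi_A(T^mx'))_{m\in Q_R}$ is a limit of nilsequences of degree $|A|-1$, with complexity bounded independently of $R$.

If $u\perp Z_{\Lambda,|A|-1}$, then the $U^{|A|}(Q_R)$ norm of $m\mapsto u(T^mx')$ tends to $0$ in mean as $R\to\infty$. The converse in (I1) gives
$$\int u\Phi_A=\int\mathbb E_{m\in Q_R}(u\Phi_A)\circ T^m\longrightarrow0.$$
Thus $\Phi_A\in Z_{\Lambda,|A|-1}\subseteq Z_{\Lambda_A,|A|-1}$. ∎

Now build a tower $X=X_0\leftarrow X_1\leftarrow\cdots$. Consider the pairs $(f,\boldsymbol\Lambda)$ with $f$ in a countable dense subset of some $L^2(X_i)$. There are countably many, and we schedule each infinitely often. At stage $j$, choose $X_{j+1}$ so that, for the scheduled pair, $\|\mathbb E(f\mid\mathsf S_{\boldsymbol\Lambda}(X_{j+1}))\|_2$ is within $2^{-j}$ of its supremum over all extensions of $X_j$.

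Let $\tilde X$ be the inverse limit. No extension of $\tilde X$ increases $\|\mathbb E(f\mid\mathsf S_{\boldsymbol\Lambda})\|_2$ for a scheduled pair. By density, the same holds for all $f\in L^2(\tilde X)$.

So if $f\perp\mathsf S_{\boldsymbol\Lambda}(\tilde X)$, then $f$ is orthogonal to $\mathsf S_{\boldsymbol\Lambda}$ in every extension. Lemma 7.1 gives $\|f\|_{\boldsymbol\Lambda}=0$. Hence $Z(\boldsymbol\Lambda)=\mathsf S_{\boldsymbol\Lambda}$ in $\tilde X$, for every $\boldsymbol\Lambda$. ∎
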